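\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}[1]{\noindent\textsc{Proof of Lemma #1.}}

\begin{document}

\title{UNIQUENESS IN LAW FOR MUTUALLY CATALYTIC BRANCHING WITH ANY NUMBER OF TYPES.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent We study $K$ populations that diffuse on the circle. Each branches at a rate that is a positive linear combination of the local densities of the others. The densities solve a system of stochastic heat equations with degenerate square root noise. Uniqueness in law has been known, by self-duality, for two types with a common diffusion constant. We prove it for any number of types, any diffusion constants and any positive interaction rates, when the initial densities are Lipschitz and have no common zero. The proof applies the parametrix method to an approximating particle system. Branching rates are frozen in a small space-time box, where one type then becomes a sum of independent families. A local limit bound for such sums yields smoothness of the transition operator, and this identifies the law of every solution.
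\vskip .2in
\noindent \textsl{2020 MSC:} primary 60H15, secondary 60J68, 60K35

\noindent \textsl{Short title:} Multitype mutually catalytic branching.

\section{Introduction.}

This paper is about nonnegative solutions of the system
\begin{equation}\label{spde}
\partial_tu_i=\frac{D_i}{2}\,\partial_y^2u_i+\sqrt{u_i\,c_i(u)}\;\dot B_i,\qquad
c_i(u)=\sum_{j\ne i}\gamma_{ij}u_j,\qquad 1\le i\le K,
\end{equation}
where $\dot B_1,\dots,\dot B_K$ are independent space-time white noises. A type branches only where other types are present. The noise coefficients are H\"older continuous of order $1/2$, and both the densities $u_i$ and the branching rates $c_i(u)$ can vanish. Our main result is uniqueness in law on the circle, for all $K\ge2$ and all positive $D_i$ and $\gamma_{ij}$.

For $K=2$ and $D_1=D_2$ the model is due to Dawson and Perkins (1998). Mytnik (1998) proved its uniqueness by a self-duality, which Etheridge and Fleischmann (2004) extended to correlated noises. This duality needs two types with the same motion. The uniqueness problem for more types goes back to Fleischmann and Xiong (2001), who constructed a cyclic version of the model. Without space, catalytic networks were treated by Dawson and Perkins (2006) and Kliem (2009), with perturbation methods that go back to Athreya, Barlow, Bass and Perkins (2002). See also Xiong and Xu (2026). To our knowledge, uniqueness for (\ref{spde}) has remained open for every $K\ge3$, and for $K=2$ with $D_1\ne D_2$.

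General results on stochastic heat equations do not apply. The pathwise theorem of Mytnik and Perkins (2011) needs a H\"older exponent above $3/4$, and pathwise uniqueness fails already for super-Brownian motion [Li and Sun (2026)]. The uniqueness theorems of Bass and Perkins (2012) and Han (2026) need nondegenerate noise. Li, Xiong and Yang (2026) treat a single population with a density dependent branching rate.

Our starting point is the approach of Konakov and Mammen (2000, 2006) to Markov chains on short time intervals. They compare the chain with a frozen chain, which is a sum of independent variables, and insert local limit estimates for the sum into the parametrix expansion. We do this for a chain of branching particles, and estimate finite differences of its transition operator with respect to added particles, which we call marks.

Three further steps are needed. First, the rates are frozen only in a small box around one mark, because freezing them everywhere gives too large an error. Second, a mark that sees no catalyst is not smoothed at all. We show that its total influence stays small until it meets enough catalyst. Third, the error terms contain differences of higher order. We therefore treat all orders together and improve a trivial bound in finitely many steps.

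Section 2 states the result. Section 3 sets up the parametrix method for the particle system. Section 4 contains the bounds for the frozen system, and Section 5 those for local densities. In Section 6 we estimate the terms of the parametrix representation. The theorem is proved in Section 7.

\section{Results.}

Let $\TT=\mathbb{R}/\mathbb{Z}$, with distance $|y-z|$ and balls $B(y,l)$. Let $P^i_t$ be the semigroup on $\TT$ generated by $\frac12D_i\partial_y^2$. We make the following assumptions.
\begin{description}
\item[(A1)] $K\ge2$, $D_i>0$, $\gamma_{ii}=0$, and $\gamma_{ij}>0$ for all $i\ne j$.
\item[(A2)] The initial functions $u_i(0,\cdot)$ are nonrandom, nonnegative and Lipschitz, and $\sum_iu_i(0,y)>0$ for all $y\in\TT$.
\end{description}
A solution of (\ref{spde}) is a nonnegative, jointly continuous, adapted field $u$, on any filtered space that carries the noises, such that
\[
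u_i(t,y)=P^i_tu_i(0,\cdot)(y)+\int_0^t\!\!\int_\TT p^i_{t-s}(y-z)\sqrt{u_ic_i(u)}(s,z)\,B_i(ds,dz).
\]
Here $p^i_t$ is the kernel of $P^i_t$. Solutions are constructed by the usual tightness argument [Shiga (1994), Dawson and Perkins (1998)]. Our concern is uniqueness.

\begin{theorem}
Assume (A1) and (A2). Then any two solutions of (\ref{spde}) with the same initial value have the same law on $C([0,\infty)\times\TT,\mathbb{R}_+^K)$.
\end{theorem}

\noindent\textbf{Discussion and remarks}

\textbf{1.} The matrix $(\gamma_{ij})$ need not be symmetric, and no constant is assumed to be small. Each type may vanish initially on whole intervals.

\textbf{2.} Positivity of the total density in (A2) persists for all times (Lemma 7). Together with (A1) this implies that a type of small density has a branching rate that is bounded below. The proof depends on this fact, so it does not cover the cyclic model of Fleischmann and Xiong, in which some $\gamma_{ij}$ vanish. We also do not treat the whole line.

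\textbf{3.} Write $S=\sum_iu_i$ and $M_t=\sup_yS(t,y)$. The noise coefficients are at most $CS$. We use the following standard consequences of the Burkholder, Gronwall and Kolmogorov inequalities [Walsh (1986), Shiga (1994)]. They hold on bounded time intervals and for all $p\ge1$.
\begin{description}
\item[(S1)] $\EE\sup_tM_t^p<\infty$ and $\EE[\sup_{t\le s\le t+1}M_s\mid\mathcal{F}_t]\le CM_t$.
\item[(S2)] $\|u(t,y)-u(t,z)\|_{L^p}\le C_p|y-z|^{1/2}$. The paths are H\"older continuous of every order below $1/4$ in time and below $1/2$ in space.
\item[(S3)] Consider a stochastic convolution with predictable integrand bounded by $C$, over a time interval of length $C\rho^2$. Its supremum norm exceeds $\rho^{1/4}$ with probability $O(\rho^p)$ as $\rho\to0$.
\end{description}

\section{Parametrix method for the particle system.}

Let $E=\TT\times\{1,\dots,K\}$. A point $x\in E$ has a type $\iota(x)$, and its position is also written $x$. Fix a solution $u$, a time $T$, a continuous $g\ge0$ on $[0,T]\times E$, and $\delta\in(0,1)$ with $\delta\le S(0,\cdot)\le1/\delta$. Put $g_t=0$ for $t>T$. Constants may depend on these data but not on the large integer $n$. We set
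\[
\eps=n^{-1/2},\qquad \lambda=1/100,\qquad L=\log n .
\]
Let $\varphi$ be a smooth even probability density, supported in $[-1,1]$, with $\varphi\ge1/2$ on $[-1/2,1/2]$. Put $\varphi_l=l^{-1}\varphi(\cdot/l)$ for $l\le1/4$. A measure $\mu=(\mu_i)$ on $E$ has local densities
\[
\mu_i(l,y)=\int\varphi_l(y-z)\,\mu_i(dz).
\]

A configuration $\eta$ is a finite sum of unit masses on $E$. We associate with it the measure $\mu=\eta/n$. In the particle system, particles of type $i$ move as Brownian motions with variance parameter $D_i$. A particle at $x$ splits in two at rate $nr(x,\eta)/2$ and dies at the same rate, where
\[
r(x,\eta)=\sum_j\gamma_{\iota(x)j}\,\mu_j(\eps,x).
\]
There is no explosion, since the number of particles makes the steps of a simple random walk. Put $\nabla_xF(\eta)=F(\eta+\delta_x)-F(\eta)$. For a finite list $X$ of points of $E$ put $\nabla_X=\prod_{x\in X}\nabla_x$ and $\delta_X=\sum_{x\in X}\delta_x$. With $\Gamma(y,z)=\frac12\gamma_{\iota(y)\iota(z)}\varphi_\eps(y-z)$, the branching part of the generator is
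\begin{equation}\label{gen}
\mathcal{B}F(\eta)=\frac n2\sum_{y\in\eta}r(y,\eta)\nabla_y^2F(\eta-\delta_y)
=\sum_{y,z\in\eta}\Gamma(y,z)\nabla_y^2F(\eta-\delta_y).
\end{equation}

Let $\chi:\mathbb{R}\to[0,1]$ be smooth, equal to $0$ on $[\delta,1/\delta]$ and to $1$ outside $[\delta/2,2/\delta]$. Define
\[
V_t(\mu)=\mu(g_t)+n^\lambda\int_\TT\chi\Big(\sum_i\mu_i(n^{-\lambda},y)\Big)dy .
\]
The first term is our test functional. The second penalizes very small and very large total densities. We write $V_t(\eta)$ for $V_t(\eta/n)$, and $u_t$ for the measure with density $u(t,\cdot)$. For every nonempty list $Z$,
\begin{equation}\label{dV}
|\nabla_ZV_t(\eta)|\le C_{|Z|}\,n^{(\lambda-1)|Z|}.
\end{equation}
For the particle system $(\eta_s)$ we will estimate
\[
U_t(\eta)=\EE\Big[\exp\Big(-\int_t^TV_s(\eta_s)ds\Big)\Bigm|\eta_t=\eta\Big],\qquad
G_t(\eta,X)=\nabla_XU_t(\eta).
\]
The points of $X$ are the marks. Clearly $|G|\le2^{|X|}$, and $G_T=0$ if $X\ne\emptyset$.

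Let $\bP_t$ be the semigroup under which particles, and marks if there are any, move as independent Brownian motions without branching. The backward equation is
\begin{equation}\label{back}
U_t=\bP_{t'-t}U_{t'}+\int_t^{t'}\bP_{s-t}(\mathcal{B}U_s-V_sU_s)\,ds,\qquad t\le t'\le T.
\end{equation}
The following form of Duhamel's formula needs no smoothness.

\begin{lemma}
Suppose that functions $F_t,f_t$ and signed measures $\pi_t,\nu_t$ satisfy, for $t_0\le t\le t_1$,
\[
F_t=\bP_{t_1-t}F_{t_1}+\int_t^{t_1}\bP_{s-t}f_s\,ds,\qquad
\pi_t=\pi_{t_0}\bP_{t-t_0}+\int_{t_0}^t\nu_s\bP_{t-s}\,ds .
\]
Suppose also that, uniformly in $t$, the functions grow at most polynomially in the number of particles, and that this number has all moments under $|\pi_t|$ and $|\nu_t|$. Then
\[
\pi_{t_1}F_{t_1}-\pi_{t_0}F_{t_0}=\int_{t_0}^{t_1}(\nu_sF_s-\pi_sf_s)\,ds.
\]
\end{lemma}

\pf{1} The left side is $\int\nu_s\bP_{t_1-s}F_{t_1}ds-\int\pi_{t_0}\bP_{t-t_0}f_t\,dt$. Insert $\bP_{t_1-s}F_{t_1}=F_s-\int_s^{t_1}\bP_{t-s}f_t\,dt$ and apply Fubini's theorem. This is allowed because $\bP$ preserves the number of particles. \hfill$\square$

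\medskip
We connect $u$ with the particle system by Poisson sampling, a classical device for branching processes [see Kurtz and Rodrigues (2011)]. Given $u$, let $\Pi_t$ be a Poisson configuration with intensity $nu_t$. Put $\mathcal{K}_t=\exp(-\int_0^tV_s(u_s)ds)$.

\begin{lemma}
We have $\EE\mathcal{K}_T-\EE U_0(\Pi_0)=T_1+T_2$, where
\begin{align*}
T_1&=\frac n2\int_0^T\EE\Big[\mathcal{K}_s\sum_{x\in\Pi_s}\big(c_{\iota(x)}(u(s,x))-r(x,\Pi_s)\big)\nabla_x^2U_s(\Pi_s-\delta_x)\Big]ds,\\
T_2&=\int_0^T\EE\big[\mathcal{K}_s\,(V_s(\Pi_s)-V_s(u_s))\,U_s(\Pi_s)\big]ds .
\end{align*}
\end{lemma}

\pf{2} Put $\pi_tF=\EE[\mathcal{K}_tF(\Pi_t)]$ and
\[
\nu_sF=\EE\Big[\mathcal{K}_s\Big(\frac n2\sum_{x\in\Pi_s}c_{\iota(x)}(u(s,x))\nabla_x^2F(\Pi_s-\delta_x)-V_s(u_s)F(\Pi_s)\Big)\Big].
\]
Let $F(\eta)=\prod_{x\in\eta}(1-f(x))$, with $f$ smooth and $0\le f\le1$. Then $\EE[F(\Pi_t)\mid u]=e^{-nu_t(f)}$ and $\nabla_x^2F=f(x)^2F$. The function $\bP_tF$ has the same form, with $P_tf=(P^i_tf_i)$ in place of $f$. Apply It\^o's formula to $\mathcal{K}_s\exp(-nu_s(P_{t-s}f))$ and use Mecke's formula for Poisson processes. This gives the equation for $\pi_t$ in Lemma 1, tested against $F$. Such $F$ determine finite signed measures. Now apply Lemma 1 with (\ref{back}). \hfill$\square$

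\medskip
Next we compare the particle system with a \emph{reference process} $(\eta_s,X_s)$. It is given by a rate function $\tilde r(x,\eta)\in[0,L]$ and a killing rate $\tilde V\in\{0,V\}$. Particles and marks move as independent Brownian motions. A particle at $x$ splits at rate $n\tilde r(x,\eta)/2$ and dies at the same rate. A mark at $x$ creates new particles at $x$, also at rate $n\tilde r(x,\eta)/2$. The process is killed at rate $\tilde V$. In the next lemma all functions are zero after killing, and $X-z+y$ is the list $X$ with $z$ removed and $y$ added.

\begin{lemma}
For a reference process started from $(\eta,X)$ at time $t$, and for $t\le t'\le T$,
\begin{equation}\label{par}
G_t(\eta,X)=\EE\, G_{t'}(\eta_{t'},X_{t'})+\int_t^{t'}\EE\,(H_1+\dots+H_5)(s,\eta_s,X_s)\,ds,
\end{equation}
where
\begin{align*}
H_1&=\sum_{z\in X}\sum_{y\in\eta}\Gamma(y,z)\,G_s(\eta+\delta_z-\delta_y,\,X-z+y+y),\\
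H_2&=\sum_{y,z\in X}\Gamma(y,z)\,G_s(\eta+\delta_z,\,X-z+y),\\
H_3&=-\sum_{\emptyset\ne Z\subset X}\nabla_ZV_s(\eta)\,G_s(\eta+\delta_Z,\,X-Z),\\
H_4&=\frac n2\sum_{y\in\eta}(r-\tilde r)(y,\eta)\,G_s(\eta-\delta_y,\,X+y+y),\\
H_5&=\frac n2\sum_{y\in X}(r-\tilde r)(y,\eta)\,G_s(\eta,\,X+y)-(V_s-\tilde V_s)(\eta)\,G_s(\eta,X).
\end{align*}
\end{lemma}

\pf{3} Apply $\nabla_X$ to (\ref{back}). It commutes with $\bP$ when the marks move. The last expression in (\ref{gen}) gives
\[
\nabla_X\mathcal{B}U(\eta)=\sum_{y,z\in\eta\cup X}\Gamma(y,z)\,\nabla_y^2\nabla_{X\setminus\{y,z\}}U\big(\eta+1_{\{z\in X\}}\delta_z-1_{\{y\in\eta\}}\delta_y\big).
\]
The terms with $z\in X$ are $H_1+H_2$. Those with $z\in\eta$ describe branching of the particles and creation by the marks, with rate function $r$. The product rule gives $-\nabla_X(VU)=-VG+H_3$. Apply Lemma 1, with $\pi_s$ the law of the killed reference process and $\nu_s$ its jump and killing part. The differences between the true rates and the reference rates give $H_4+H_5$. \hfill$\square$

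\section{Bounds for the frozen system based on sums of independent variables.}

In this section there is one type, and particles split and die at a constant rate $a>0$. Let $Q_\tau(\zeta)$ be the law at time $\tau$ of the system started from $\zeta$. It is the convolution of the laws $Q_\tau(\delta_z)$, $z\in\zeta$. Let $\mathbf{o}$ be the unit mass at the empty configuration, and let $\|\cdot\|$ be the total variation norm.

The first lemma is a one-sided spine decomposition [compare Geiger (1999)].

\begin{lemma}
Let a mark $Y$ start at $x$ and create particles at rate $a$. Let $\xi$ be the configuration of their descendants at time $\tau$. Then
\[
\mathrm{Law}(\xi+\delta_{Y_\tau})-\mathrm{Law}(\xi)=Q_\tau(\delta_x)-\mathbf{o}.
\]
\end{lemma}

\pf{4} Test against $F(\eta)=\prod_{z\in\eta}(1-f(z))$. The function $\psi_s(z)=1-Q_s(\delta_z)F$ solves $\partial_s\psi=\frac12D_i\psi''-a\psi^2$ with $\psi_0=f$. The left side gives
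$-\EE[f(Y_\tau)\exp(-a\int_0^\tau\psi_{\tau-s}(Y_s)ds)]$. By the Feynman--Kac formula this is $-\psi_\tau(x)$. \hfill$\square$

\medskip
The second lemma is our local limit bound. Its proof extracts a Bernoulli part from each summand, as in McDonald (1979).

\begin{lemma}
Put $\Sigma=\|Q_\tau(\zeta)*(Q_\tau(\delta_x)-\mathbf{o})\|$. Then $\Sigma\le2/(a\tau)$. If $\zeta(B(x,l))+1\ge\rho l$ for all $0<l\le\sqrt\tau$, then also
\[
\Sigma\le C(\rho\,a\,\tau^{3/2})^{-1/2}.
\]
\end{lemma}

\pf{5} A family survives to time $s$ with probability $p_s=(1+as)^{-1}$. This gives the first bound. Put $p=p_\tau$. The family has size $k\ge1$ at time $s$ with probability $p_s^2(1-p_s)^{k-1}$. So the probability that exactly one particle at time $s$ has descendants at time $\tau$ is
\[
\sum_{k\ge1}kp_s^2(1-p_s)^{k-1}p_{\tau-s}(1-p_{\tau-s})^{k-1}=(1+a(\tau-s))p^2 .
\]
Let $s_j=2^{-j-1}\tau$ for $j\ge0$. Let $A_j$ be the event that $j$ is the least index for which this happens at time $s_j$. Its probability $\pi_j$ satisfies
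\[
\pi_0\le p,\qquad \pi_j=ap^2s_j\le1-p\quad(j\ge1).
\]

Lift the motions to $\mathbb{R}$. On $A_j$ the position of the common ancestor at time $s_j$ is Gaussian, and it is independent of the genealogy and of the later displacements. Let $\omega_k\le Ce^{-ck^2}$ be the probability that its distance from $x$ lies in $[(k-1)\sqrt{s_j},k\sqrt{s_j})$. Let $R_{jk}$ be the law of the final configuration given this event and $A_j$. Then
\[
Q_\tau(\delta_x)-\mathbf{o}=\sum_{j\ge0,\,k\ge1}\pi_j\omega_k(R_{jk}-\mathbf{o}).
\]

Let $|z-x|\le\sqrt{s_j}/k$. On the $k$-th shell, the Gaussian density centred at $z$ is at least a constant $c\le1$ times the one centred at $x$. Hence $Q_\tau(\delta_z)\ge\alpha_{jk}(\mathbf{o}+R_{jk})$, where
\[
\alpha_{0k}=c(1-p)\pi_0\omega_k,\qquad\alpha_{jk}=c\pi_j\omega_k\quad(j\ge1).
\]
The number $m$ of such points $z\in\zeta$ satisfies $m+1\ge\rho\sqrt{s_j}/k$. Thus $Q_\tau(\zeta)$ is a mixture of laws that have the convolution factor $(\frac12\mathbf{o}+\frac12R_{jk})^{*N}$, where $N$ is binomial with parameters $m$ and $2\alpha_{jk}$. The convolution of this factor with $R_{jk}-\mathbf{o}$ has norm at most $2\max_l\binom Nl2^{-N}\le2(N+1)^{-1/2}$. Also $\EE(N+1)^{-1}\le(2\alpha_{jk}(m+1))^{-1}$. Since $\sum_k\sqrt{k\omega_k}<\infty$, we get
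\[
\Sigma\le C\Big(\frac{p}{(1-p)\rho\sqrt\tau}\Big)^{1/2}+C\sum_{j\ge1}\Big(\frac{ap^2\sqrt{s_j}}{\rho}\Big)^{1/2}.
\]
The claim follows from $p\le p/(1-p)=1/(a\tau)$. \hfill$\square$

\section{Bounds on local densities.}

Repeated use of Lemmas 2 and 3 leads to the following processes on $[0,T+1]$. An \emph{admissible process of order $N$} is built as follows.
\begin{enumerate}
\item[(i)] Up to a nonrandom time $t_0$ it is $\mu_s=u_s$. At $t_0$ it is replaced by $\Pi_{t_0}/n$. The instant just before this replacement counts as a separate time.
\item[(ii)] Afterwards $\mu_s=\eta_s/n$. The pair $(\eta_s,X_s)$ has at most $N$ marks and evolves as a reference process, with an arbitrary predictable rate function $\tilde r\in[0,L]$.
\item[(iii)] At no more than $N$ nonrandom times $s\ge t_0$, at most $N$ particles are added or removed and the marks are chosen anew, in an adapted way.
\item[(iv)] A killing clock rings at rate $V_s(\mu_s)$. It may be switched off in at most $N$ intervals, each of length at most $n^{-\lambda}$. The process is \emph{alive} until the clock rings, and we let it run on afterwards.
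\end{enumerate}
By (S1) and Burkholder's inequality, each moment of $\sup_s\mu_s(E)$ is bounded by a power of $L$.

A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Following Erd\H{o}s, Knowles and Yau (2013), we write $\xi\prec\xi'$ if, for every $\alpha>0$, $\xi\le n^\alpha\xi'$ holds w.o.p. These statements are uniform over nonrandom parameters and over all admissible processes of any fixed order.

All variables below have moments bounded by powers of $n$. By the H\"older and Markov inequalities, $\prec$ is therefore preserved, up to negligible additive errors, under conditional expectations and under integration over time. All our bounds exceed a fixed negative power of $n$, so these errors can be dropped.

For $\theta=(t,l,y)$ with $1/n\le l\le1/4$, put $v_i(\theta)=\mu_{t,i}(l,y)$ and
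\[
\Delta=\Delta(\theta,\theta')=|t-t'|^{1/2}+|y-y'|+l+l'+\frac1{nl}+\frac1{nl'}.
\]
The next lemma says that a density is more regular where it is small. For stochastic heat equations this effect is familiar from Mytnik and Perkins (2011).

\begin{lemma}
For fixed $t,t'$, and simultaneously for all $l,l',y,y'$,
\begin{equation}\label{reg}
|v_i(\theta)-v_i(\theta')|\prec\sqrt{\Delta\,v_i(\theta)}+\Delta .
\end{equation}
Moreover w.o.p., if the process is alive at time $t$, then
\begin{equation}\label{tot}
\delta/4\le\sum_i\mu_{t,i}(l,y)\le4/\delta\qquad\text{for all $y$ and }\eps\le l\le n^{-\lambda}.
\end{equation}
\end{lemma}

\pf{6} We omit the index $i$ and first fix $\theta$ and $\theta'$. Put
\[
f_\theta(s,z)=1_{\{s\le t\}}(P_{t-s}\varphi_l)(y-z),\qquad f=f_\theta-f_{\theta'} .
\]
Let $d=|t-t'|^{1/2}+|y-y'|+l+l'$, $s_0=\min(t,t')-d^2$ and $\rho=l+\sqrt{t-s}$. Gaussian bounds give
\begin{align}
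|f_\theta|+\rho|\partial_zf_\theta|&\le C\rho^{-1}e^{-|y-z|/\rho}\qquad(s\le t),\label{near}\\
|f|+\rho|\partial_zf|&\le Cd\rho^{-2}e^{-|y-z|/\rho}\qquad(s\le s_0).\label{far}
\end{align}
The analogue of (\ref{near}) holds for $\theta'$. In particular $|f|/n\le C\Delta$.

By It\^o's formula, $v(\theta)-v(\theta')$ is the sum of the following terms.
\begin{itemize}
\item The initial term $u_0(f(0,\cdot))$. It is $O(d)$ by (A2).
\item The changes in (iii), which are $O(\Delta)$.
\item The compensator of creation by the marks. It is bounded by $NL\int\sup_z|f|\,ds\prec\Delta$.
\item The centred Poisson sum at time $t_0$, whose summands are $O(\Delta)$.
\item A martingale with jumps $O(\Delta)$.
\end{itemize}
Let $\mathcal{Q}$ be the conditional variance of the Poisson sum plus the predictable bracket of the martingale. Creation contributes at most $NLn^{-1}\int\sup_zf^2ds\prec1/n\le\Delta^2$ to it. Hence
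\[
\mathcal{Q}\prec\int\mu_s\big(f^2+n^{-1}(\partial_zf)^2\big)ds+n^{-1}u_{t_0}(f(t_0,\cdot)^2)+\Delta^2 .
\]
A martingale with jumps at most $J$ exceeds $x$, while its bracket is at most $\sigma^2$, with probability at most $\exp(-x^2/(2\sigma^2+2Jx))$ [Freedman (1975)]. The same bound holds for the Poisson sum. A union bound over dyadic values of $\sigma$ gives
\begin{equation}\label{self}
|v(\theta)-v(\theta')|\prec\sqrt{\mathcal{Q}}+\Delta .
\end{equation}

Suppose that, for some nonrandom $A\ge1$ and all pairs $\theta,\theta''$,
\begin{equation}\label{boot}
v(\theta'')\prec v(\theta)+A\,\Delta(\theta,\theta'').
\end{equation}
Covering $\TT$ by intervals of length $\min(\rho,1/4)$, we get
\[
\mu_s(e^{-|y-\cdot|/\rho})\prec\rho\,\big(v(\theta)+A\Delta+A\rho\big).
\]
The same holds with $y'$ and $l'+\sqrt{t'-s}$ in place of $y$ and $\rho$. For $s>s_0$ we have $\rho\le Cd$. There we use (\ref{near}), for $\theta$ and $\theta'$ separately, together with
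\[
\int_{s_0}^t\rho^{-1}(1+n^{-1}\rho^{-2})\,ds\le C\Delta.
\]
For $s\le s_0$ we have $\rho\ge d$. There we use (\ref{far}) together with
\[
\int_0^{s_0}\frac{d^2}{\rho^3}\Big(1+\frac1{nd^2}\Big)\big(v(\theta)+A\Delta+A\rho\big)ds\le C\Delta\big(v(\theta)+A\Delta L\big).
\]
The Poisson term is $\prec\Delta(v(\theta)+A\Delta)$ in both ranges. So $\mathcal{Q}\prec\Delta v(\theta)+A\Delta^2$, and (\ref{self}) gives
\[
|v(\theta)-v(\theta')|\prec\sqrt{\Delta v(\theta)}+\sqrt A\,\Delta .
\]
Thus (\ref{boot}) holds with $\sqrt A$ in place of $A$. It holds trivially with $A=n^2$. After finitely many steps $A$ is below any given positive power of $n$. This proves (\ref{reg}) for fixed $\theta,\theta'$. The simultaneous statement follows from a grid of mesh $n^{-4}$, because $v$ is Lipschitz in $(l,y)$ with constant $Cn^2\mu_t(E)$.

Taking scale $1/4$ for $\theta$ in (\ref{reg}) shows that all local densities are $\prec1$. So their increments are $\prec\sqrt\Delta$. Suppose that (\ref{tot}) fails at $(t,l,y)$. Comparison with $u_0$ shows that $t>n^{-\lambda/2}$ w.o.p. Also w.o.p., the function $\chi$ in $V_s$ equals $1$ on at least half of $[t-n^{-\lambda/2},t]\times B(y,n^{-\lambda/4})$. The accumulated killing rate is then at least $cn^{\lambda/4}$, so survival has negligible probability. \hfill$\square$

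\medskip
To remove the cutoff $\chi$ we need positivity of $S$. For equal $D_i$ this is close to the theorem of Mueller (1991). For unequal $D_i$ the sum $S$ does not solve a heat equation. We use a barrier in the spirit of Krylov and Safonov (1980).

\begin{lemma}
Almost surely, $S(t,y)>0$ for all $t\le T$ and $y\in\TT$.
\end{lemma}

\pf{7} We first show an approximate Harnack inequality. There is a constant $C_0$ such that a.s., for all small $\rho$, all $t\in[\rho^2,T-\rho^2]$ and $|y-y'|\le\rho$,
\begin{equation}\label{harn}
S(t,y)\le C_0\Big[S(t+\rho^2,y')+\rho^{1/4}\sup_{\mathcal{R}}S+2^{-\rho^{-3}}\sup_{|s-t|\le\rho^2}M_s\Big].
\end{equation}
Here $\mathcal{R}=[t-\rho^2,t+\rho^2]\times B(y,3\rho)$.

Let $\varrho$ be dyadic. Consider times $s_0\in\varrho^2\mathbb{Z}\cap[0,T]$, arcs $J$ with endpoints in $\varrho\mathbb{Z}$, and levels $\Lambda=2^kM_{s_0}$ with integers $|k|\le\varrho^{-3}$. Let $N_i$ be the stochastic convolution of $\sqrt{u_ic_i}\,1_J1_{\{S\le\Lambda\}}$ on $[s_0,s_0+32\varrho^2]$. The number of choices is polynomial in $1/\varrho$. By (S1), (S3) and the Borel--Cantelli lemma, a.s. for all small $\varrho$ and all choices,
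\[
\sup|N_i|\le\varrho^{1/4}\Lambda,\qquad\sup_{s_0\le s\le s_0+1}M_s\le2^{\varrho^{-3}}M_{s_0}.
\]
Given $\rho,t,y$, choose $\varrho\in(\rho/4,\rho/2]$, $s_0\in[t-\rho^2,t-\rho^2/2]$ and $J$ with $B(y,2\rho)\subset J\subset B(y,3\rho)$. Let $\Lambda$ be the least level that bounds $S$ on $[s_0,t+\rho^2]\times J$. Inside this rectangle $u_i-N_i+\varrho^{1/4}\Lambda$ is a nonnegative solution of the heat equation. Apply the classical parabolic Harnack inequality to it and sum over $i$. This gives (\ref{harn}).

Now suppose that $S$ first vanishes at time $t_*\le T$, at the point $x$. Choose $A$ and $\vartheta\in(0,1)$ such that $(3/2)^A$ and $\vartheta^{-1/10}$ are at least $2C_0$. For small $s_*$, for $0<s<s_*$ and with $d=|y-x|$, put
\[
\Phi(s,y)=s^{-1/10}(s_*-s)^Ae^{-Ad^2/s}.
\]
By (S2), $S(t_*-s,y)\le C(s+d^2)^{1/5}$ with a random $C$. So $\Phi(s,y)S(t_*-s,y)$ tends to $0$, uniformly in $y$, at both ends of $(0,s_*)$. It therefore has a positive maximum at some $(s,y)$. Put $t=t_*-s$ and
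\[
\rho^2=\min\{s^2/d^2,\ (s_*-s)/2,\ (1-\vartheta)s\}.
\]
Obtain $y'$ by moving $y$ towards $x$ by the distance $d\rho^2/s\le\rho$.

From $(s,y)$ to $(s-\rho^2,y')$ none of the three factors of $\Phi$ decreases. The last one is multiplied by $\exp(Ad^2\rho^2/s^2)$. By the choice of $\rho$, one of the three is multiplied by at least $2C_0$. Maximality gives $C_0S(t+\rho^2,y')\le S(t,y)/2$.

For $|s'-s|\le\rho^2$ we have $\vartheta s\le s'\le2s$, $s_*-s'\ge(s_*-s)/2$ and $(d+3\rho)^2/s'\le d^2/s+16/\vartheta$. So maximality also gives
\[
\sup_{\mathcal{R}}S\le CS(t,y),\qquad\sup_{|t'-t|\le\rho^2}M_{t'}\le Ce^{C/\rho^2}S(t,y),
\]
with $C$ depending only on $A$ and $\vartheta$. Since $\rho^2\le s_*$, this contradicts (\ref{harn}) when $s_*$ is small. \hfill$\square$

\section{Bounds on the terms of the parametrix representation.}

Let $W=n^\omega$, with fixed $\omega\in[3\lambda,1]$. We will test the bound that each mark contributes a factor of about $W/n$ to $G$. Put
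\[
\kappa=\tfrac1{24},\qquad\beta=\tfrac1{400},\qquad\ell=W^{-1/2},\qquad b=\ell W^\kappa,\qquad\ell_1=bW^\kappa .
\]
Note that $\eps\le\ell\le n^{-\lambda}$. For a configuration $\eta$ put $v_j(y)=\mu_j(\ell,y)$ and
\[
w_j(y)=W\,\frac{v_j(y)+\ell_1}{v_j(y)+b}\in[W,W^{1+\kappa}].
\]
For $x\in E$ of type $i$ put $v(x)=v_i(x)$, $w(x)=w_i(x)$ and $c(x)=\sum_j\gamma_{ij}v_j(x)$. A mark $x$ is \emph{active} if $c(x)\ge b$, and \emph{dormant} otherwise. The weight of a state is
\[
\cW(\eta,X)=\prod_{x\in X}\frac{w(x)}n .
\]

We record three consequences of Lemma 6. First, there is $c_0>0$ such that w.o.p., if the process is alive at time $t$, then for all $x$
\begin{equation}\label{nd}
c_0\le\max(v(x),c(x))\le C,\qquad r(x,\eta)\le C .
\end{equation}
Second, let $v_j$ refer to time $t$. If $|s-t|\le\ell^2$, $|z-y|\prec\ell$ and $\eps\le l\le\ell$, then
\begin{equation}\label{osc}
|\mu_{s,j}(l,z)-v_j(y)|\prec\sqrt{\ell\,(v_j(y)+\ell)} .
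\end{equation}
So $v_j+\ell$ and $w_j$ change by factors $\prec1$ over such distances and times. The same is true when boundedly many particles are added or removed. Third,
\begin{equation}\label{key}
(v_j+\ell)\,w_j^2\prec W^2\sqrt{v_j+b}\prec W^2 .
\end{equation}
Indeed, if $v_j\ge\ell_1$ then $w_j\le2W$. If $v_j<\ell_1$ then $W^{2\kappa}\sqrt{v_j+b}\le2W^{3\kappa-1/4}\le2$.

We first treat dormant marks. Write $\EE_t$ for conditional expectation given the past at time $t$. Suppose that an admissible process is alive at time $t\le T$ and that all its marks are dormant. Continue it with $\tilde r=\min(r,L)$ and $\tilde V=V$. For the next lemma put $t_k=t+k\ell_1^2$. Let $k_*$ be the first $k$ such that $t_k\ge T$, or the process is dead at $t_k$, or some mark is active at $t_k$.

\begin{lemma}
(a) Fix $k$ and $s\in[t_k,t_{k+1}]$. On $\{k<k_*\}$, every mark satisfies $c\prec\ell_1$ at time $s$. Also, w.o.p., every mark has $v\ge c_0/2$, and marks of different types are at least $\ell_1L^3$ apart.

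(b) For every mark $Y$ and every $j\ne\iota(Y)$,
\[
\EE_t\int_t^{t_{k_*}}\mu_{s,j}(\eps,Y_s)\,ds\prec\ell_1^3 .
\]
\end{lemma}

\pf{8} We work on $\{k<k_*\}$. At time $t_k$ a mark $Y$ of type $i$ has $c<b$, and hence $v\ge c_0$ by (\ref{nd}). Apply (\ref{reg}) with $\Delta\prec\ell_1$, at time $s$, on $B(Y_{t_k},2\ell_1L^3)$, and at the scales $\eps$ and $\ell$. There the density of type $i$ is at least $c_0/2$ w.o.p., and all other densities are $\prec\ell_1$. W.o.p. marks move less than $\ell_1L$ in one step. This proves (a). It also shows that in this ball the rate $\tilde r$ of type $j$ is bounded below by a positive constant, w.o.p.

For (b), let $q_\sigma$ be the Gaussian kernel on $\TT$ with variance $\sigma$. Put $D=D_i+D_j$, $h=\ell_1/L$ and
\[
m_k=\int q_{D\ell_1^2}(Y_{t_k}-z)\,\mu_{t_k,j}(dz),\qquad a_k=\mu_{t_k,j}(\ell,Y_{t_k}).
\]
We use an elementary comparison. Change the variance of $q_{D\ell_1^2}$ by $O(h^2)$ and convolve with a probability measure on $[-h,h]$. This changes the kernel by a bounded factor on $B(0,\ell_1L)$, and both kernels are negligible outside this ball. We omit negligible errors from now on.

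The marks move autonomously, so we may condition on their paths. Branching is critical, so the mean of $\mu_{s,j}$ follows the heat flow, apart from creation by marks of type $j$. By (a), that creation has a negligible effect near $Y$. The comparison and the inequality $q_{D\sigma}\le\ell_1\sigma^{-1/2}q_{D\ell_1^2}$, for $\sigma\le\ell_1^2$, give
\begin{equation}\label{first}
\EE_{t_k}a_{k+1}\le Cm_k,\qquad\EE_{t_k}\int_{t_k}^{t_{k+1}}\mu_{s,j}(\eps,Y_s)\,ds\le C\ell_1^2m_k .
\end{equation}

Next put $f_s=(P^j_{t_{k+1}-s}\varphi_\ell)(Y_{t_{k+1}}-\cdot)$. Given the paths of the marks, $\mu_{s,j}(f_s)$ is a martingale, up to the negligible creation term. Its final value is $a_{k+1}$, and its bracket is at least $\int\mu_{s,j}(\tilde rf_s^2)ds$. For $h^2\le t_{k+1}-s\le2h^2$ we have $f_s\ge(Ch)^{-1}$ on $B(Y_{t_{k+1}},h)$, because $\ell\le h$. By the comparison, the $\EE_{t_k}$-mean of the $\mu_{s,j}$-mass of this ball is at least $hm_k/C$. Hence
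\begin{equation}\label{second}
\EE_{t_k}a_{k+1}^2\ge hm_k/C .
\end{equation}

On the other hand, $a_{k+1}\le Cb$ if $k+1<k_*$, and $a_{k+1}\prec\ell_1$ if $k+1=k_*$. Let $I=\EE_t\sum_{k<k_*}m_k$. Summing (\ref{second}) and using (\ref{first}), we get
\[
hI/C\le CbI+\EE_ta_{k_*}^2 .
\]
Since $b/h\to0$, it follows that $I\prec\ell_1^2/h\prec\ell_1$. The second bound in (\ref{first}) now gives (b). \hfill$\square$

\medskip
For an integer $p\ge0$, let $\mathbf{H}(W,p)$ be the following statement. For admissible processes of every order, at each time $t\le T$ after the Poisson sampling, on the event that the process is alive,
\[
|G_t(\eta_t,X_t)|\prec\cW(\eta_t,X_t)\,W^{-\beta\min(p,|X_t|)} .
\]

\begin{lemma}
If $\omega\ge4\lambda$, then $\mathbf{H}(W,p)$ implies $\mathbf{H}(W,p+1)$.
\end{lemma}

\pf{9} Let $(\eta,X)$ be the state at time $t$, and let $m=|X|$. The case $m=0$ is trivial. For $m\ge1$ we continue the process by a reference process and use (\ref{par}). Every state at which $G$ is then evaluated belongs to an admissible process of larger order. So $\mathbf{H}(W,p)$ applies to it. It applies to all $y\in\eta_s$ at once, since the worst $y$ can be chosen in (iii).

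Define the \emph{cost} of a term $\alpha\,G_s(\eta',X')$ to be $|\alpha|\,\cW(\eta',X')/\cW(\eta,X)$. For every $m'\ge0$,
\[
\max(1,m-m')+\min(p,m')\ge\min(p+1,m).
\]
So the terms with $m'$ marks obey the required bound if their total cost, integrated in time and averaged under $\EE_t$, is
\begin{equation}\label{goal}
\prec W^{-\beta\max(1,m-m')} .
\end{equation}

\medskip\noindent\textit{Case 1: some mark $x$ is active.} Let $i$ be its type. Put $v=v(x)$, $c=c(x)$ and $q=(v+b)c$. By (\ref{nd}), $c_0b\le q\le C$. Let $\tau$ be the largest dyadic number that does not exceed $(qW^{2-\kappa/8})^{-2/3}$. Then
\begin{equation}\label{tau}
\tau\le CW^{-1-7\kappa/12}\le\ell^2 .
\end{equation}
There are $O(L)$ possible values of $\tau$. We treat each separately, so that $\tau$ is nonrandom.

Let $J=B(x,2\ell L)$ and $J'=B(x,2\ell L+\eps)$. We freeze the rates in $J'$ as follows.
\begin{itemize}
\item For type $i$ in $J'$, put $\tilde r=c$.
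\item For a type $j\ne i$ in $J'$, obtain $\tilde r$ from $r$ by replacing $\mu_i(\eps,\cdot)$ with the constant $v$.
\item Outside $J'$, put $\tilde r=r$.
\end{itemize}
All these rates are truncated at $L$. By (\ref{nd}) the truncation contributes negligibly to $H_4$ and $H_5$. We take $\tilde V=0$ and $t'=\min(t+\tau,T)$ in (\ref{par}). By (\ref{osc}) and (\ref{tau}), the weights of the marks change by factors $\prec1$ during $[t,t']$.

\medskip\noindent\textit{Treatment of $H_1$, $H_2$, $H_3$ and $H_5$.} By (\ref{osc}) and (\ref{key}), the cost of $H_1$ is
\begin{equation}\label{h1}
\prec\sum_{z\in X_s}\ \sum_{j\ne\iota(z)}\frac{\mu_{s,j}(\eps,z)\,w_j(z)^2}{w(z)}\prec W .
\end{equation}
Its time integral is $\prec W^{-7\kappa/12}$.

Two marks are independent Brownian motions, so $\EE_t\int_t^{t'}\Gamma(y_s,z_s)ds\le C\sqrt\tau$. Thus $H_2$ costs $\prec W^{\kappa-1/2}$ in total.

By (\ref{dV}), the term of $H_3$ that removes the marks $Z$ costs $\prec(n^\lambda/W)^{|Z|}\le W^{-3|Z|/4}$.

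By (\ref{osc}) we have $|r-\tilde r|\prec\sqrt\ell$. Thus $H_5$ costs $\prec\tau(\sqrt\ell\,W^{1+\kappa}+n^\lambda)\prec W^{\kappa-1/4}$ in total. All these bounds satisfy (\ref{goal}).

\medskip\noindent\textit{Treatment of $H_4$.} Only particles in $J'$ contribute. By (\ref{osc}), the number of those of type $j$ is $\prec n\ell(v_j(x)+\ell)$. Also $|r-\tilde r|\prec\sqrt{\ell c}$ for type $i$, and $|r-\tilde r|\prec\sqrt{\ell(v+b)}$ for the other types. For $j\ne i$ we have $v_j(x)+b\le Cc$, because $x$ is active. By (\ref{key}), the cost of $H_4$ is therefore
\[
\prec\ell\sqrt{\ell c}\;W^2\sqrt{v+b}+\ell\sqrt{\ell(v+b)}\;W^2\sqrt c=2\ell^{3/2}W^2\sqrt q .
\]
Its time integral is
\[
\prec q^{-1/6}W^{-1/12+\kappa/12}\le Cb^{-1/6}W^{-1/12+\kappa/12}=CW^{-\kappa/12}.
\]
Since $\kappa/12>\beta$, this satisfies (\ref{goal}).

\medskip\noindent\textit{Treatment of the leading term.} This term vanishes if $t'=T$, so let $t'=t+\tau$. Let $\zeta$ consist of the particles of $\eta$ of type $i$ in $B(x,\ell)$. Run three independent systems:
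\begin{itemize}
\item the reference process started from $(\eta-\zeta,X-x)$, with final state $(\eta',X')$;
\item the system of Section 4 with $a=nc/2$, started from $\zeta$, with final state $\zeta'$;
\item the system of Lemma 4 with the same $a$, with final state $(\xi,Y_\tau)$.
\end{itemize}
In the reference process, particles of type $i$ in $J$ branch at rate $a$ and do not enter any rate. So the superposition of the three systems is the reference process from $(\eta,X)$, until a particle or mark of the last two systems leaves $J$. Branching is critical, so the expected number of lines of descent that leave $J$ is at most $C(|\zeta|+nL)e^{-L^2/C}$. This is negligible.

Up to a negligible error, the leading term is thus the integral of $G_{t'}$ against the signed measure
\[
\mathrm{Law}(\eta'+\zeta'+\xi+\delta_{Y_\tau},X')-\mathrm{Law}(\eta'+\zeta'+\xi,X').
\]
By Lemma 4 and independence, its norm is at most the quantity $\Sigma$ of Lemma 5. Each of the two laws is negligibly far in total variation from that of an admissible state with $m-1$ marks. Under each of them,
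\[
|G_{t'}|\prec\cW(\eta,X-x)\,W^{-\beta\min(p,m-1)} .
\]
The right side is known at time $t$. So the leading term counts as a term with $m-1$ marks and cost $\prec n\Sigma/w(x)$.

Suppose that $v\le b$. Then $c\ge c_0$, $q\le Cb$ and $w(x)\ge W^{1+\kappa}/2$. The first bound of Lemma 5 gives $n\Sigma\le C/\tau\le CW^{1+7\kappa/12}$. The cost is $\prec W^{-5\kappa/12}$.

Suppose that $v>b$. For $1/n\le l\le\ell$, (\ref{reg}) gives $v\prec\mu_i(l,x)+\ell+1/(nl)$. The term $\ell$ can be dropped because $v>\ell W^\kappa$. Hence, for each $\alpha>0$, w.o.p.
\[
\zeta(B(x,l))+1\ge n^{1-\alpha}v\,l\qquad(0<l\le\ell),
\]
the range $l<1/n$ being trivial. The second bound of Lemma 5 gives
\[
n\Sigma\prec(vc\,\tau^{3/2})^{-1/2}\le CW^{1-\kappa/16}.
\]
The cost is $\prec W^{-\kappa/16}$, and $\kappa/16>\beta$. This completes Case 1.

\medskip\noindent\textit{Case 2: all marks are dormant.} Continue the process as in Lemma 8. Apply (\ref{par}) on the successive intervals $[t_k,t_{k+1}]$, up to time $\min(t_{k_*},T)$. By Lemma 8(a), every mark has $w\le2W$ w.o.p. in this period. So the weight $\cW$ grows by at most a constant factor.

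The terminal term vanishes if the process is dead or has reached $T$. Otherwise some mark is active. Then Case 1, applied at each of the $O(n)$ times $t_k$, gives the required bound.

The terms $H_4$ and $H_5$ vanish w.o.p. by (\ref{nd}). So does $H_2$, by Lemma 8(a) and $\gamma_{ii}=0$. The term $H_3$ is bounded as in Case 1. By the first estimate in (\ref{h1}) and by Lemma 8(b), the total cost of $H_1$ is
\[
\prec W^{1+2\kappa}\ell_1^3=W^{8\kappa-1/2}=W^{-1/6}.
\]
This satisfies (\ref{goal}) and completes the proof. \hfill$\square$

\begin{lemma}
For admissible processes, at each time $t\le T$ after the Poisson sampling, on the event that the process is alive,
\[
\max_{x\in\eta_t}|\nabla_x^2U_t(\eta_t-\delta_x)|\prec n^{-2+9\lambda}.
\]
\end{lemma}

\pf{10} The statement $\mathbf{H}(n,0)$ holds because $|G|\le2^{|X|}$. Suppose that $\mathbf{H}(W,0)$ holds with $\omega\ge4\lambda$. Lemma 9 gives $\mathbf{H}(W,p)$ for all $p$. Hence $|G|\prec\cW\,W^{-\beta|X|}$ for every order.

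Put $W'=W^{1-\beta/2}$, and denote the corresponding quantities by primes. Then $\ell_1\le\ell_1'$ and $b'\le bW^{\beta/4}$. By (\ref{reg}), $v\prec v'+\ell'$ and $v'\prec v+\ell'$. So
\[
\frac w{w'}=W^{\beta/2}\cdot\frac{v+\ell_1}{v'+\ell_1'}\cdot\frac{v'+b'}{v+b}\prec W^{3\beta/4}.
\]
Thus $\mathbf{H}(W',0)$ holds. After finitely many such steps we reach $\mathbf{H}(W,0)$ with $3\lambda\le\omega<4\lambda$. Now remove the maximizing particle $x$ and place two marks at $x$. Since $w^2\le n^{8\lambda(1+\kappa)}\le n^{9\lambda}$, the claim follows. \hfill$\square$

\section{Proof of the main result.}

We estimate the two terms in Lemma 2.

\medskip\noindent\textit{Treatment of the term $T_1$.} Consider the admissible process that is sampled at time $s$. Given $u$, it is alive at that time with probability $\mathcal{K}_s$. So Lemma 10 bounds the second differences in $T_1$.

The rate $r(x,\Pi_s)$ involves only types other than $\iota(x)$. By (S2), its conditional mean given $u$ differs from $c_{\iota(x)}(u(s,x))$ by $O(\sqrt\eps)$ in $L^2$. Its conditional variance is at most $CM_s/(n\eps)$. With (S1) this gives
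\[
\EE\sum_{x\in\Pi_s}\big|c_{\iota(x)}(u(s,x))-r(x,\Pi_s)\big|\le Cn\big(\sqrt\eps+(n\eps)^{-1/2}\big)\le Cn^{3/4}.
\]
Hence $|T_1|\le Cn\cdot n^{3/4}\cdot n^{-2+10\lambda}\le Cn^{-1/8}$.

\medskip\noindent\textit{Treatment of the term $T_2$.} The function $\chi$ is Lipschitz and $0\le U\le1$. The variance formula for Poisson sums gives
\[
|T_2|\le Cn^{-1/2}+Cn^\lambda(n^{1-\lambda})^{-1/2}\le Cn^{-1/8}.
\]

\medskip\noindent\textit{Removal of the cutoff.} We have shown that
\begin{equation}\label{conv}
|\EE\mathcal{K}_T-\EE U_0(\Pi_0)|\le Cn^{-1/8}.
\end{equation}
The number $\EE U_0(\Pi_0)$ depends on $u$ only through its initial value. Let $p_\delta(u)$ be the probability that $S$ leaves $[\delta,1/\delta]$ somewhere in $[0,T]\times\TT$. Outside that event $\mathcal{K}_T=\exp(-\int_0^Tu_s(g_s)ds)$.

Let $u'$ be a second solution with the same initial value. Apply (\ref{conv}) to both solutions and let $n\to\infty$. We obtain
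\[
\Big|\EE\,e^{-\int_0^Tu_s(g_s)ds}-\EE\,e^{-\int_0^Tu'_s(g_s)ds}\Big|\le p_\delta(u)+p_\delta(u').
\]
By Lemma 7 and continuity, the right side tends to $0$ as $\delta\to0$. So the random measures $u_s(dx)ds$ and $u'_s(dx)ds$ on $[0,T]\times E$ have the same Laplace functional, and hence the same law. A continuous density is a measurable function of its measure, and $T$ is arbitrary. This proves Theorem 1. \hfill$\square$

\section*{References.}

\begin{description}
\item[Athreya, S. R., Barlow, M. T., Bass, R. F. and Perkins, E. A.] (2002). Degenerate stochastic differential equations and super-Markov chains. \textsl{Probab. Theory Rel. Fields} \textbf{123}, 484--520.
\item[Bass, R. F. and Perkins, E. A.] (2012). On uniqueness in law for parabolic SPDEs and infinite-dimensional SDEs. \textsl{Electron. J. Probab.} \textbf{17}. arXiv:1102.5257.
\item[Dawson, D. A. and Perkins, E. A.] (1998). Long-time behavior and coexistence in a mutually catalytic branching model. \textsl{Ann. Probab.} \textbf{26}, 1088--1138.
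\item[Dawson, D. A. and Perkins, E. A.] (2006). On the uniqueness problem for catalytic branching networks and other singular diffusions. \textsl{Illinois J. Math.} \textbf{50}, 323--383.
\item[Erd\H{o}s, L., Knowles, A. and Yau, H.-T.] (2013). Averaging fluctuations in resolvents of random band matrices. \textsl{Ann. Henri Poincar\'e} \textbf{14}, 1837--1926.
\item[Etheridge, A. M. and Fleischmann, K.] (2004). Compact interface property for symbiotic branching. \textsl{Stoch. Proc. Appl.} \textbf{114}, 127--160.
\item[Fleischmann, K. and Xiong, J.] (2001). A cyclically catalytic super-Brownian motion. \textsl{Ann. Probab.} \textbf{29}, 820--861.
\item[Freedman, D. A.] (1975). On tail probabilities for martingales. \textsl{Ann. Probab.} \textbf{3}, 100--118.
\item[Geiger, J.] (1999). Elementary new proofs of classical limit theorems for Galton--Watson processes. \textsl{J. Appl. Probab.} \textbf{36}, 301--309.
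\item[Han, Y.] (2026). Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime. arXiv:2611.07310.
\item[Kliem, S.] (2009). Degenerate stochastic differential equations for catalytic branching networks. \textsl{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{45}, 943--980.
\item[Konakov, V. and Mammen, E.] (2000). Local limit theorems for transition densities of Markov chains converging to diffusions. \textsl{Probab. Theory Rel. Fields} \textbf{117}, 551--587.
\item[Konakov, V. and Mammen, E.] (2006). Accuracy of diffusion approximations for high frequency Markov data. arXiv preprint, February 2006.
\item[Krylov, N. V. and Safonov, M. V.] (1980). A property of the solutions of parabolic equations with measurable coefficients. \textsl{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{44}, 161--175.
\item[Kurtz, T. G. and Rodrigues, E. R.] (2011). Poisson representations of branching Markov and measure-valued branching processes. \textsl{Ann. Probab.} \textbf{39}, 939--984.
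\item[Li, P.-S. and Sun, Z.] (2026). Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. arXiv:2612.17220.
\item[Li, P.-S., Xiong, J. and Yang, X.] (2026). Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise. arXiv:2612.06210.
\item[McDonald, D. R.] (1979). On local limit theorem for integer valued random variables. \textsl{Theory Probab. Appl.} \textbf{24}.
\item[Mueller, C.] (1991). On the support of solutions to the heat equation with noise. \textsl{Stochastics Stochastics Rep.} \textbf{37}, 225--245.
\item[Mytnik, L.] (1998). Uniqueness for a mutually catalytic branching model. \textsl{Probab. Theory Rel. Fields} \textbf{112}, 245--253.
\item[Mytnik, L. and Perkins, E.] (2011). Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case. \textsl{Probab. Theory Rel. Fields} \textbf{149}, 1--96.
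\item[Shiga, T.] (1994). Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \textsl{Canad. J. Math.} \textbf{46}, 415--437.
\item[Walsh, J. B.] (1986). An introduction to stochastic partial differential equations. \textsl{Lecture Notes in Math.} \textbf{1180}, 265--439. Springer, Berlin.
\item[Xiong, J. and Xu, W.] (2026). Pathwise uniqueness for cyclically catalytic branching diffusions. arXiv:2607.22220.
\end{description}

\end{document}
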